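\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pv}{\mathrm{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Planar Coulomb gas in a Jordan domain at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

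\begin{abstract}
We consider $n$ charges with logarithmic repulsion, kept inside a bounded Jordan domain $D$ by a hard wall, at inverse temperature $0<\beta\le2$. Let $\bar Z_n^\beta(D)$ be the partition function, normalized by a power of the capacity so as to be scale invariant. When $\partial D$ is analytic we prove that
\[
\lim_{n\to\infty}\log\frac{\bar Z_n^\beta(D)}{\bar Z_n^\beta(\D)}=\frac{c(\beta)}{24}\,I^L(\partial D),
\qquad c(\beta)=1-\frac{3(4-\beta)^2}{2\beta}.
\]
Here $I^L$ is the Loewner energy and $c(\beta)$ is the central charge of $\mathrm{SLE}_\beta$. Johansson and Viklund proved this in the determinantal case $\beta=2$, which was the only known case.

We also show that the particles that stay away from the wall converge to a conformally invariant point process with an explicit intensity, and that harmonic linear statistics are asymptotically Gaussian.

The main new tool is a correlation inequality: for $\beta\le2$, the planar Coulomb gas is negatively correlated for every reference measure. We deduce it from the case $\beta=2$ by immersing the gas in a dielectric made of small circular conductors, each of which is itself a Coulomb gas on a curve.
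\end{abstract}

\tableofcontents

\section{Introduction}

Fix a bounded Jordan domain $D\subset\C$ with boundary $\eta$, and place $n$ equal charges in $D$. They repel each other through the logarithmic potential, and the only external force comes from a hard wall along $\eta$. At inverse temperature $\beta>0$ their positions have the density
\begin{equation}\label{density}
\frac{1}{n!\,Z_n^\beta(D)}\,|\Delta(z)|^\beta,\qquad \Delta(z)=\prod_{i<j}(z_i-z_j),
\end{equation}
on $D^n$, where
\[
Z_n^\beta(D)=\frac1{n!}\int_{D^n}|\Delta(z)|^\beta\prod_{i=1}^n d^2z_i
\]
is the \emph{partition function}. Most of the charges are pushed to the wall, and the leading term of the \emph{free energy} $\log Z_n^\beta(D)$ sees only the logarithmic capacity $\cp(D)$.

The problem is to find how the free energy depends on the shape of $D$, down to terms of order one. Johansson and Viklund \cite{JV} solved it for $\beta=2$, where $Z_n^\beta(D)$ is a determinant. For a gas living on a curve or an arc, the answer is known at every temperature \cite{CJ,CJV}. We solve the problem for a domain with analytic boundary in the whole range $0<\beta\le2$. Our strategy follows the treatment of arcs by Courteaut, Johansson and Viklund \cite{CJV}: we deform the shape to a reference shape and identify the variation as a Schwarzian derivative. The new difficulty is that infinitely many particles remain inside $D$ in the limit, and they contribute to the constant term.

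\subsection{Main results}

\subsubsection*{Set-up and first statement}

Let $g$ be the conformal map of $\D^*=\{|\omega|>1\}$ onto the exterior of $\eta$, with $g(\infty)=\infty$ and $g'(\infty)=\cp(D)$. Let $F:D\to\D$ be a Riemann map and $f=F^{-1}$. The \emph{Loewner energy} of $\eta$ is \cite{TT,Wang}
\[
I^L(\eta)=\frac1\pi\int_{\D}\Big|\frac{f''}{f'}\Big|^2d^2z+\frac1\pi\int_{\D^*}\Big|\frac{g''}{g'}\Big|^2d^2z+4\log\Big|\frac{f'(0)}{g'(\infty)}\Big|.
\]
Put
\[
\bar Z_n^\beta(D)=\frac{Z_n^\beta(D)}{\cp(D)^{\beta n(n-1)/2+2n}},\qquad c(\beta)=1-\frac{3(4-\beta)^2}{2\beta}.
\]

\begin{thm}\label{thm:main}
Let $0<\beta\le2$ and let $D$ be bounded by an analytic Jordan curve $\eta$. Then
\begin{equation}\label{main}
\lim_{n\to\infty}\log\frac{\bar Z_n^\beta(D)}{\bar Z_n^\beta(\D)}=\frac{c(\beta)}{24}\,I^L(\eta).
\end{equation}
\end{thm}

Since $c(2)=-2$, the case $\beta=2$ is the limit $-I^L(\eta)/12$ of \cite[Theorem 1.2]{JV}. We use that theorem once, to evaluate an integral that does not depend on $\beta$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proofs}.

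\subsubsection*{Statements for the bulk and for linear statistics}

The two terms of $c(\beta)$ have different origins. The negative one comes from the mean field of the particles inside $D$. Let $\rho_k^n$ be the $k$-point correlation function of \eqref{density}, and let $\lambda=|F'|/(1-|F|^2)$ be the hyperbolic density of $D$.

\begin{thm}\label{thm:bulk}
Under the assumptions of Theorem~\ref{thm:main}, $\rho_k^n$ increases with $n$ to a locally bounded function $\rho_k^D$ on $D^k$. For every conformal map $F$ of $D$ onto $\D$,
\begin{equation}\label{covariance}
\rho_k^D(x_1,\dots,x_k)=\rho_k^{\D}(F(x_1),\dots,F(x_k))\prod_{i=1}^k|F'(x_i)|^2 .
\end{equation}
Moreover, $\rho_1^D=\dfrac{4-\beta}{\pi\beta}\,\lambda^2$.
\end{thm}

For $\beta=2$ the limit is the determinantal process of the Bergman kernel \cite{PV}.

The term $1$ in $c(\beta)$ comes from the fluctuations of the charge on the wall. Let $\nu_e$ be the equilibrium measure of $\eta$. For smooth $u$ on $\eta$, let $u^e$ be its bounded harmonic extension to both sides of $\eta$, and set $\Dir(u,v)=\frac1\pi\int_\C\nabla u^e\cdot\nabla v^e\,d^2z$.

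\begin{thm}\label{thm:clt}
Under the assumptions of Theorem~\ref{thm:main}, let $u$ be real and harmonic in a neighborhood of $\overline D$. Then
\[
\lim_{n\to\infty}\log\E\exp\Big(\sum_{i=1}^nu(z_i)-n\int u\,d\nu_e\Big)
=\frac1{4\beta}\Dir(u,u)+\frac{4-\beta}{4\beta}\,\Dir\big(u,\log|g'\circ g^{-1}|\big).
\]
\end{thm}

Theorem~\ref{thm:clt} is proved in Section~\ref{sec:var}, and Theorem~\ref{thm:bulk} in Section~\ref{sec:proofs}.

\subsection{A correlation inequality}

For a finite, compactly supported measure $\tau$ on $\C$, write
\[
Z_n(\tau)=\frac1{n!}\int|\Delta|^\beta\,d\tau^{\otimes n},\qquad d\tau_a(x)=|x-a|^\beta d\tau(x),\qquad\tau_{z,a}=(\tau_z)_a.
\]
A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. For a set $S$ of indices, let $\Delta_S$ be the Vandermonde determinant of $(z_i)_{i\in S}$ and let $w^S=\prod_{i\in S}w_i$.

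\begin{thm}\label{thm:stable}
Let $0<\beta\le2$. For distinct $z_1,\dots,z_m\in\C$ and $1\le n\le m$, the polynomial $\sum_{|S|=n}|\Delta_S|^\beta w^S$ is stable. Consequently, for all $\tau$, all $z,a\in\C$ and all $n\ge2$,
\begin{equation}\label{rayleigh}
|z-a|^\beta\,Z_n(\tau)\,Z_{n-2}(\tau_{z,a})\le Z_{n-1}(\tau_z)\,Z_{n-1}(\tau_a).
\end{equation}
\end{thm}

In the language of \cite{BBL}, the gas is strongly Rayleigh. Inequality \eqref{rayleigh} says that a particle at $a$ makes a particle at $z$ less likely. The range of $\beta$ is sharp: for $\tau=\delta_1+\delta_{-1}$, $n=2$, $z=0$ and $a\to\infty$, it becomes $2^\beta\le4$. The proof is in Section~\ref{sec:stable}.

\subsection{Example: the ellipse}

If $g(\omega)=\omega+q/\omega$ with $0\le q<1$, the Grunsky operator is diagonal with entries $q^k$, and $I^L(\eta)=-12\sum_k\log(1-q^{2k})$; see \cite{TT,JV}. Theorem~\ref{thm:main} gives
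\[
\lim_{n\to\infty}\frac{Z_n^\beta(D)}{Z_n^\beta(\D)}=\prod_{k=1}^\infty(1-q^{2k})^{-c(\beta)/2}.
\]
For $\beta=2$ the ratio at finite $n$ is exactly $\prod_{k\le n}(1-q^{2k})$. For $\beta=1$ the exponent in the limit is $25/4$.

\subsection{Discussion}

For the gas on a smooth Jordan curve, the constant term is
\[
\frac1{24}I^L(\eta)+\frac18\Big(\sqrt{\beta/2}-\sqrt{2/\beta}\Big)^2I^F(\eta),
\]
where $I^F$ is the Fekete--Pommerenke energy. This was proved in \cite{CJ}; see \cite{WZ} for a non-rigorous derivation and \cite{JW} for external potentials. The formula for an arc has the same structure \cite{CJV}. In \eqref{main} there is no Fekete term, and the limit is M\"obius invariant. Its exponential is the Onsager--Machlup functional of the $\mathrm{SLE}_\kappa$ loop measure \cite{CW} with $\kappa=\beta$. We do not have a direct explanation of this coincidence. In physics, \eqref{density} describes counter-ions at a charged wall \cite{ST}.

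We take three ideas from \cite{CJV} and its predecessors \cite{Joh,CJ}. The first is the change of variables by vector fields in the equilibrium parametrization of the curve. The second is the integration of a Schwarzian variational formula along a family of analytic curves. The third is that a gas on a curve has Gaussian fluctuations governed by the Dirichlet energy, that is, it behaves like a conductor. We use this last fact in a new way, to build a dielectric. The array of conductors that we need is the coated disc assemblage of Hashin and Shtrikman \cite{HS}. Loop equations for two-dimensional gases go back, in rigorous form, to work such as \cite{AHM}.

Theorem~\ref{thm:stable} is well known for $\beta=2$ \cite{BBL}. For $\beta=1$ and real points it follows from Purbhoo's theorem on totally nonnegative Grassmannians \cite{Pur}. The weaker property of log-concavity is known for fractional powers of determinantal measures \cite{ALOV,BH}. We do not know of an earlier proof of the general statement.

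We prove nothing for $\beta>2$, where \eqref{rayleigh} fails. The intensity in Theorem~\ref{thm:bulk} vanishes at $\beta=4$, and we conjecture that \eqref{main} holds up to that value. For $\beta=2$, the result of \cite{JV} covers all Weil--Petersson curves; we do not address the optimal regularity for $\beta<2$.

\section{Preliminaries}\label{sec:prel}

Throughout, $0<\beta\le2$ and
\[
b=\beta/2,\qquad Q=2-b,\qquad\text{so that}\qquad c(\beta)=1-3Q^2/b.
\]
We write $\partial,\dbar$ for the Wirtinger derivatives, $SF$ for the Schwarzian derivative, and $d(z)=\operatorname{dist}(z,\eta)$.

\subsection{Interpolation of domains}\label{sec:interp}

After an affine change of variables, $g(\omega)=\omega+O(1/\omega)$. As $\eta$ is analytic, $g$ is univalent on $\{|\omega|>r_0\}$ for some $r_0<1$. Put $g_t(\omega)=tg(\omega/t)$ for $0<t\le1$ and $g_0(\omega)=\omega$, and let $D_t$ be the interior of $g_t(\T)$. These domains have capacity one and join $\D$ to the given domain. Each $g_t$ is univalent on $\{|\omega|>r_0\}$ and depends smoothly on $t\in[0,1]$.

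From now on $D$ is any member of this family and $g$ is its exterior map. For $R>1$, let $U_R$ be the interior of $g(R\T)$. Given $t_0$, normalize the Riemann maps of $D_t$, for $t$ near $t_0$, at a common point. By the Carath\'eodory kernel theorem and Schwarz reflection, they are conformal on a fixed neighborhood of $\overline D_{t_0}$ and converge uniformly there as $t\to t_0$. By compactness, the estimates below are therefore uniform in $t$.

Constants $C,c,\varepsilon,n_0$ may depend on $\beta$, on the family, and on auxiliary radii. They do not depend on $n$, $t$, or the potential $V$ introduced below. The letter $K$ denotes a set $\{z\in D:d(z)\ge\delta_0\}$, and constants may depend on $\delta_0$.

\subsection{Faber polynomials}

The Faber polynomials $\Phi_j$ are defined by
\begin{equation}\label{faber}
\frac{\omega g'(\omega)}{g(\omega)-z}=\sum_{j\ge0}\Phi_j(z)\,\omega^{-j},
\qquad\text{equivalently}\qquad
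\log\frac{g(\omega)-z}{\omega}=-\sum_{j\ge1}\frac{\Phi_j(z)}{j}\,\omega^{-j}.
\end{equation}
We use the following standard facts; see \cite{Pom}. One has $\Phi_0=1$ and $\int\Phi_j\,d\nu_e=0$ for $j\ge1$. For $R>r_0$, $|\Phi_j|\le CR^j$ on $g(R\T)$. A function holomorphic and bounded by $M$ on $U_R$ is the sum of a Faber series whose $j$th coefficient is at most $MR^{-j}$.

For a real harmonic function $V=V_0+\Re\sum_{j\ge1}V_j\Phi_j$ on a neighborhood of $\overline D$, put
\[
\|V\|_R=\sum_{j\ge1}|V_j|R^j,\qquad
X(V)=\sum_{i=1}^nV(z_i)-n\int V\,d\nu_e=\Re\sum_{j\ge1}V_j\xi_j,\qquad \xi_j=\sum_{i=1}^n\Phi_j(z_i).
\]
We extend $X$ linearly to complex harmonic functions.

\subsection{The Green function}

Let $G(z,x)$ be the Green function of $D$, and let
\[
\ell_z(x)=\log|z-x|+G(z,x)=\log\big|1-F(z)\overline{F(x)}\big|-\log\Big|\frac{F(z)-F(x)}{z-x}\Big|.
\]
We split the Cauchy kernel as
\begin{equation}\label{split}
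\kk_z(x):=\frac1{z-x}=\kappa_z(x)+u_z(x),\qquad \kappa_z=-2\partial_zG(z,\cdot),\qquad u_z=2\partial_z\ell_z.
\end{equation}
For $z\in K$, the function $u_z$ is harmonic and uniformly bounded on a fixed neighborhood of $\overline D$. Also,
\begin{equation}\label{kappa}
\kappa_z(x)=\frac{F'(z)(1-|F(x)|^2)}{(F(z)-F(x))(1-F(z)\overline{F(x)})},\qquad |\kappa_z(x)|\le\frac{C\,d(x)}{|z-x|}\quad(z\in K).
\end{equation}
Since $\ell_z(z)=-\log\lambda(z)$, direct differentiation gives
\begin{equation}\label{lambda}
u_z(z)=-\partial\log\lambda,\qquad \partial\dbar\log\lambda=\lambda^2,\qquad \partial^2\log\lambda-(\partial\log\lambda)^2=\tfrac12SF.
\end{equation}

\subsection{Correlation functions}

For real $V$, harmonic near $\overline D$, let $\E_V$ be the expectation for the gas with density proportional to $|\Delta|^\beta\prod_ie^{V(z_i)}$ on $D^n$, and let $\E=\E_0$. Its correlation functions are denoted $\rho_k^{n,V}$. When $n$ and $V$ are understood we write $\rho=\rho_1^{n,V}$ and $h(x,y)=\rho_2^{n,V}(x,y)-\rho(x)\rho(y)$. Since the number of particles is fixed,
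\begin{equation}\label{sumrule}
\int_Dh(x,y)\,d^2y=-\rho(x).
\end{equation}
For complex random variables, $\Cov$ is bilinear and $\Var Y=\E|Y-\E Y|^2$.

For distinct $x_1,\dots,x_k\in D$, let $\E^x$ be the expectation for the gas \eqref{density} conditioned to have particles at these points. Let $Y$ be a bounded symmetric function of the configuration. Tilting \eqref{density} by $e^Y$ multiplies $\rho_k^n(x)$ by
\begin{equation}\label{palm}
\E^x[e^Y]\big/\E[e^Y].
\end{equation}

\section{Stability and proof of Theorem~\ref{thm:stable}}\label{sec:stable}

By the theorems of Gauss--Lucas and Hurwitz, the class consisting of the stable polynomials and zero is closed under differentiation, under setting a variable equal to a real number, and under limits of bounded degree.

Fix $z_1,\dots,z_m$ and $n$. Call a positive function $A(S)$ of the $n$-element subsets of $\{1,\dots,m\}$ stable if $\sum_SA(S)w^S$ is stable. Write $A\simeq A'$ if $A(S)/A'(S)=a_0\prod_{i\in S}a_i$ with positive $a_i$. Stability is preserved by $\simeq$, since the variables can be rescaled.

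For signed measures, let $I(\sigma,\sigma')=-\iint\log|x-y|\,d\sigma(x)d\sigma'(y)$ and $I(\sigma)=I(\sigma,\sigma)$. If $\sigma$ has total mass zero and potential $U^\sigma=-\int\log|\cdot-x|\,d\sigma(x)$, then $I(\sigma)=\frac1{2\pi}\int|\nabla U^\sigma|^2$.

\subsection{Conductors}

Let $B_l=\overline B(c_l,r_l)$, $1\le l\le L$, be disjoint closed discs that avoid the points $z_i$. Call a signed measure $\sigma=\sum_l\sigma_l$ \emph{admissible} if each $\sigma_l$ has a smooth density on $\partial B_l$ and total mass zero. For a signed measure $\nu$ supported off the discs, put
\[
e(\nu)=\sup_{\sigma\text{ admissible}}\{-I(\sigma)-2I(\sigma,\nu)\}.
\]
This is a quadratic form in $\nu$. Let $\delta_S=\sum_{i\in S}\delta_{z_i}$.

\begin{lemma}\label{lem:conductors}
The function $S\mapsto|\Delta_S|^2e^{e(\delta_S)}$ is stable.
\end{lemma}

\begin{proof}
We put $N$ extra particles on each circle, at $\beta=2$, and let $N\to\infty$. Let $v(z)=(1,z,\dots,z^{n+LN-1})^t$, and let $d\tau_l=\prod_{l'\ne l}|y-c_{l'}|^{-2N}|dy|$ on $\partial B_l$. The polynomial
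\[
\det\Big(\sum_{i=1}^mw_i\,v(z_i)v(z_i)^*+\sum_{l=1}^Lt_l\int vv^*\,d\tau_l\Big)
\]
is stable, because the matrix has positive definite imaginary part when all $w_i,t_l$ are in the upper half-plane. Hence the coefficient of $\prod_lt_l^N$ is stable or zero as a polynomial in $w$.

By Andr\'eief's identity, this coefficient is the generating polynomial of the $\beta=2$ gas with $N$ particles $y^l_1,\dots,y^l_N$ on each $\partial B_l$, and $n$ particles among the $z_i$. Let $\sigma_l$ be $\sum_a\delta_{y_a^l}$ minus the uniform measure of mass $N$ on $\partial B_l$. The uniform measure acts outside $B_l$ as a point charge at $c_l$. By the choice of $\tau_l$, the coefficient of $w^S$ is therefore
\begin{equation}\label{coef}
\simeq|\Delta_S|^2\,\E_N\exp\Big(-2\sum_{l<l'}I(\sigma_l,\sigma_{l'})-2\sum_lI(\sigma_l,\delta_S)\Big).
\end{equation}
Here, under $\E_N$, the points $u_a^l=(y_a^l-c_l)/r_l$ form $L$ independent circular unitary ensembles of size $N$.

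Let $p_j^l=\sum_a(u_a^l)^j$ for $j\ge1$. Since the discs are disjoint, expanding the logarithms shows that the exponential in \eqref{coef} equals $|\Psi(p)|^2$. Here $\log\Psi$ is a holomorphic polynomial of degree two in the $p_j^l$, whose coefficients do not depend on $N$ and decay exponentially in the indices $j$.

Let $\E_\infty$ make the $p_j^l$ independent standard complex Gaussians scaled so that $\E_\infty|p_j^l|^2=j$. We claim that $\E_N|\Psi|^2\uparrow\E_\infty|\Psi|^2$. Give $p_j^l$ the weight $j$, and let $\Psi_d$ be the part of $\Psi$ of weight $d$, which is a polynomial. Both laws are invariant under $p_j^l\mapsto e^{ij\theta}p_j^l$, so the mean of $|\Psi|^2$ is the sum of the means of the $|\Psi_d|^2$. Expand $\Psi_d$ in products of Schur functions, one factor for each $l$. These products are orthonormal for $\E_\infty$. For $\E_N$, those whose partitions have at most $N$ rows are orthonormal and the others vanish; see \cite{DS,Mac}. The claim follows by monotone convergence.

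Finally, a measure $\sigma_l$ of mass zero with moments $p_j^l$ has $I(\sigma_l)=\sum_j|p_j^l|^2/j$. So $\E_\infty$ is the Gaussian measure with formal density $\exp(-\sum_lI(\sigma_l))$. The form $I(\sigma)$ differs from $\sum_lI(\sigma_l)$ by a trace class form. It is also strictly positive, being a Dirichlet integral, and hence it is coercive. Completing the square gives $\E_\infty|\Psi|^2=C\,e^{e(\delta_S)}$, with $0<C<\infty$ independent of $S$. Letting $N\to\infty$ in \eqref{coef} proves the lemma.
\end{proof}

\subsection{A dielectric}

Choose one more point $z_0$. For small $\varrho$, let $\omega_i$ be the uniform probability measure on $\partial B(z_i,\varrho)$, and put $\nu_S=\sum_{i\in S}\omega_i-n\omega_0$.

\begin{lemma}\label{lem:dielectric}
Let $0<b<1$ and $\epsilon>0$. There are $\varrho>0$ and discs $B_l$, disjoint from all $\overline B(z_i,\varrho)$, such that for every $S$
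\[
bI(\nu_S)\le\inf_{\sigma\text{ admissible}}I(\nu_S+\sigma)\le bI(\nu_S)+\epsilon .
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu_S$ and $U=U^\nu$. By the energy of a vector field on a set we mean the integral of its squared length, divided by $2\pi$. In $B(z_i,\varrho)$ the potential of $\omega_i$ is constant, so $\nabla U$ is bounded there uniformly in $\varrho$. Fix $\varrho$ so that $\nabla U$ has energy less than $\epsilon/3$ on these balls.

Off the closed balls, $U$ is harmonic. By Vitali's covering theorem, we can find there finitely many disjoint closed discs $\tilde B_l=\overline B(c_l,R_l)$, of arbitrarily small radii, which leave uncovered an energy less than $\epsilon/3$. In $\tilde B_l$, expand $U-U(c_l)$ in homogeneous harmonic polynomials of degrees $j\ge1$, and let $E_{l,j}$ be the energies of their gradients. If the discs are small and lie in a fixed compact set on which $U$ is harmonic, then $\sum_l\sum_{j\ge2}E_{l,j}<\epsilon/3$, by uniform continuity of $\nabla U$. There are finitely many $S$, so one choice works for all of them, and
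\begin{equation}\label{firstmode}
I(\nu)-\sum_lE_{l,1}<\epsilon .
\end{equation}

Define $\theta\in(0,1)$ by $(1+\theta^2)/(1-\theta^2)=1/b$, and let $B_l=\overline B(c_l,\theta R_l)$. Put $a_j=(1+\theta^{2j})/(1-\theta^{2j})$, so that $1\le a_j\le a_1=1/b$. In the annulus $\tilde B_l\smallsetminus B_l$, replace the radial factor $r^j$ of the $j$th mode by a multiple of $r^j-\theta^{2j}r^{-j}$, where $r=|z-c_l|/R_l$. If the values on $\partial\tilde B_l$ are matched, the energy of the mode becomes $a_jE_{l,j}$. If the normal derivatives are matched, it becomes $E_{l,j}/a_j$.

For the lower bound, match the values. Extend the resulting function by $U(c_l)$ in $B_l$ and by $U$ outside the $\tilde B_l$, and multiply it by $b$. This gives a function $\phi$, constant on each $B_l$, whose gradient has energy at most $bI(\nu)$. For admissible $\sigma$ we have $\int\phi\,d(\nu+\sigma)=\int\phi\,d\nu=bI(\nu)$. Therefore
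\[
I(\nu+\sigma)\ge2\int\phi\,d(\nu+\sigma)-\frac1{2\pi}\int|\nabla\phi|^2\ge bI(\nu).
\]

For the upper bound, match the normal derivatives. Let $J$ be the gradient of the resulting function in the annuli, zero in the $B_l$, and $\nabla U$ elsewhere. Then $\operatorname{div}J=-2\pi(\nu+\sigma)$ for an admissible $\sigma$. Since $\nabla U^{\nu+\sigma}$ is the orthogonal projection of $J$ onto gradients,
\[
I(\nu+\sigma)\le\frac1{2\pi}\int|J|^2\le I(\nu)-(1-b)\sum_lE_{l,1}\le bI(\nu)+\epsilon,
\]
by \eqref{firstmode}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The case $\beta=2$ is a limit of the cases $\beta<2$, so let $b<1$ and take the discs of Lemma~\ref{lem:dielectric}. Outside $B(z_i,\varrho)$, the measures $\omega_i$ and $\delta_{z_i}$ have the same potential. Hence $e^{-I(\nu_S)}\simeq|\Delta_S|^2$ and, as $e$ is a quadratic form, $e^{e(\nu_S)}\simeq e^{e(\delta_S)}$. Also $e(\nu_S)=I(\nu_S)-\inf_\sigma I(\nu_S+\sigma)$. Thus
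\[
|\Delta_S|^2e^{e(\delta_S)}\simeq\exp\Big(-\inf_\sigma I(\nu_S+\sigma)\Big)=e^{-bI(\nu_S)-\epsilon_S}\simeq|\Delta_S|^\beta e^{-\epsilon_S},
\]
with $0\le\epsilon_S\le\epsilon$. The last function is stable by Lemma~\ref{lem:conductors}. Now let $\epsilon\to0$.

Next let $z\ne a$, and let $\tau$ be supported on finitely many points, at least $n$ in number and different from $z$ and $a$. Fixing the variables of these points at their masses, we see that
\[
Z_n(\tau)+x\,Z_{n-1}(\tau_z)+y\,Z_{n-1}(\tau_a)+xy\,|z-a|^\beta Z_{n-2}(\tau_{z,a})
\]
is stable. Its zero set is the graph of a real M\"obius function $y(x)$, whose determinant is the left side of \eqref{rayleigh} minus the right side. If this were positive, $y(x)$ would preserve the upper half-plane, contradicting stability. This proves \eqref{rayleigh} for such $\tau$. Both sides are weakly continuous in $\tau$, so the general case follows by approximation.
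\end{proof}

\section{Basic properties of the correlation functions}\label{sec:corr}

\subsection{Monotonicity and a density bound}

Let $\rho_k[n,w]$ be the correlation functions of $n$ particles with reference measure $w\,d^2z$, where $w$ is bounded and positive almost everywhere on $D$.

\begin{lemma}\label{lem:mono}
For all $a\in\C$ and $k\ge1$,
\begin{equation}\label{mono}
\rho_k\big[n-1,|\cdot-a|^\beta w\big]\le\rho_k[n,w],\qquad \rho_k[n-1,w]\le\rho_k[n,w],
\end{equation}
and
\begin{equation}\label{negcor}
\rho_k[n,w](x_1,\dots,x_k)\le\prod_{i=1}^k\rho_1[n,w](x_i).
\end{equation}
\end{lemma}

\begin{proof}
With $\tau=w\,d^2z$ we have $\rho_1[n,w](z)=w(z)Z_{n-1}(\tau_z)/Z_n(\tau)$. So for $k=1$ the first inequality is \eqref{rayleigh}. It extends to all $k$ by induction, using
\[
\rho_k[n,w](x_1,\dots,x_k)=\rho_1[n,w](x_1)\;\rho_{k-1}\big[n-1,|\cdot-x_1|^\beta w\big](x_2,\dots,x_k).
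\]
The same identity then gives \eqref{negcor}. The second inequality in \eqref{mono} is the limit $a\to\infty$ of the first.
\end{proof}

In particular $h\le0$. With \eqref{sumrule}, this gives
\begin{equation}\label{var}
\Var\sum_i\phi(z_i)=\frac12\iint|h(x,y)|\,|\phi(x)-\phi(y)|^2\le2\int|\phi|^2\rho .
\end{equation}

The next proof is a variant of the averaging arguments used for overcrowding estimates in \cite{Thoma}.

\begin{lemma}\label{lem:density}
For every $n$ and every $V$ harmonic near $\overline D$, we have $\rho(z)\le C\,d(z)^{-2}$, where $C$ depends only on $\beta$.
\end{lemma}

\begin{proof}
For $k\le n$, the function $H=\rho_k^{n,V}/|\Delta|^\beta$ on $D^k$ is an average of functions $\prod_ie^{V(x_i)}\prod_j|x_i-z_j|^\beta$, so it is plurisubharmonic. For $r<d(z)$, the $k$th factorial moment of the number of particles in $B(z,r)$ is
\[
r^{bk(k-1)+2k}\int_{\D^k}|\Delta(x)|^\beta H(z+rx_1,\dots,z+rx_k)\prod_i d^2x_i.
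\]
The integral is a radial subharmonic function of complex $r$, so it increases with $|r|$. Let $M(r)$ be the mean number of particles in $B(z,r)$. Jensen's inequality and \eqref{negcor} give
\[
(M(r)-k+1)_+^k\le(r/r')^{bk(k-1)}M(r')^k,\qquad r<r'<d(z).
\]
If $M(r)\ge2$, take $k=\lfloor M(r)/2\rfloor+1$ to get $M(r')\ge\frac12M(r)(r'/r)^{bM(r)/4}$. So, with $C_1=4b^{-1}\log4$, the mean number at least doubles when $\log r$ increases by $C_1/M(r)$.

Suppose that $M(d(z)/2)>\max(2,2C_1/\log2)$. Starting from $r=d(z)/2$, we can then double $M$ indefinitely while $\log r$ increases by less than $\log2$. This contradicts $M\le n$. Hence $M(d(z)/2)\le C$, and the lemma follows because $\rho$ is subharmonic.
\end{proof}

By Lemmas~\ref{lem:mono} and \ref{lem:density}, $\rho_k^n=\rho_k^{n,0}$ increases to a locally bounded limit $\rho_k^D$. It is positive at distinct points, since $\rho_k^D\ge\rho_k^k$.

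\subsection{The bulk does not feel harmonic potentials}

\begin{lemma}\label{lem:sandwich}
For each $R>1$ there are $\varepsilon,c,n_0>0$ with the following property. If $n\ge n_0$, $\|V\|_R\le\varepsilon n$ and $n'=\lfloor n/2\rfloor$, then
\[
(1-e^{-cn})\,\rho_k^{n-n'}\le\rho_k^{n,V}\le(1+e^{-cn})\,\rho_k^{n+n'} .
\]
In particular $\rho_1^{n,V}\ge c$, and $\rho_k^{n,V_n}\to\rho_k^D$ pointwise whenever $\|V_n\|_R\le\varepsilon n$.
\end{lemma}

\begin{proof}
We may assume that $V=\Re\Psi$, where $\Psi$ is holomorphic and $|\Psi|\le C\varepsilon n$ on $U_R$. Let $P_\pm$ be the Faber series of $e^{\pm\Psi/\beta}$, truncated at degree $n'$. On $D$ the relative error is at most $CR^{-n'}e^{2C\varepsilon n/\beta}$. So for small $\varepsilon$,
\[
|P_\pm|^\beta=e^{\pm V}\big(1+O(e^{-2cn})\big)\quad\text{on }D.
\]
Apply \eqref{mono} once for each zero of $P_\pm$, counting missing zeros as zeros at infinity. This gives
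\[
\rho_k\big[n,|P_+|^\beta\big]\le\rho_k[n+n',1],\qquad \rho_k\big[n-n',|P_-|^\beta e^V\big]\le\rho_k[n,e^V].
\]
Multiplying a weight by $1+O(e^{-2cn})$ multiplies the correlation functions by $1+O(ne^{-2cn})$, which proves the inequalities. The lower bound on $\rho_1^{n,V}$ follows from $\rho_1^{n-n'}\ge\rho_1^1=1/|D|$.
\end{proof}

\subsection{The mean field}

Define
\[
m(z)=\int_D\kk_z(x)\rho(x)\,d^2x+\frac1b\,\partial V(z).
\]
This function is holomorphic outside $\overline D$, where $V$ is defined, and $\dbar m=\pi\rho$ in $D$.

\begin{lemma}\label{lem:mean}
For $z\in D$,
\begin{equation}\label{bbgky}
m(z)=\frac1b\,\partial\log\rho(z)-\frac1{\rho(z)}\int_Dh(z,x)\kk_z(x)\,d^2x.
\end{equation}
For $n\ge n_0$ and $\|V\|_R\le\varepsilon n$, the functions $m$ are uniformly bounded and equicontinuous on $K$.
\end{lemma}

\begin{proof}
Differentiating the integral that defines $\rho$ gives $\partial\rho=\rho\,\partial V+b\int\rho_2^{n,V}(z,x)\kk_z(x)\,d^2x$, which is \eqref{bbgky}. The last term of \eqref{bbgky} is locally bounded. To see this, use $|h|\le\rho\otimes\rho$ and Lemma~\ref{lem:density} for $x$ near $z$, and \eqref{sumrule} for the other $x$. By Lemmas~\ref{lem:density} and \ref{lem:sandwich}, $\log\rho$ is locally bounded too. Hence the integral of $m$ against a test function is bounded.

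Locally, $m$ is the Cauchy transform of a bounded function plus a holomorphic function. The first part is bounded and equicontinuous. The second equals its average against a radial test function, so it is locally bounded, and therefore equicontinuous.
\end{proof}

\section{Variational formulas and proof of Theorem~\ref{thm:clt}}\label{sec:var}

\subsection{Variation of the partition function}

Define
\begin{equation}\label{Theta}
\Theta=bm^2-Q\,\partial m+b\Sigma,\qquad
\Sigma(z)=\iint\kk_z(x)\kk_z(y)h(x,y)+\pv\int\kk_z(x)^2\rho(x).
\end{equation}
The principal value means the distribution $-\partial_z\int\kk_z\rho$. So $\Theta$ is a distribution in $D$ and a holomorphic function just outside $\overline D$. Outside $\overline D$, $\Sigma(z)$ is the covariance of $\sum_i\kk_z(z_i)$ with itself.

Let $v$ be a smooth complex function near $\overline D$ that is holomorphic near $\eta$. Let $\Gamma$ be a positively oriented contour just outside $\eta$, and put
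\[
\mathcal L_v[\Psi]=\frac1{2\pi i}\oint_\Gamma v\,\Psi\,dz-\frac1\pi\int_D\dbar v\;\Psi\,d^2z .
\]

\begin{prop}\label{prop:var}
Let $\varphi_s$ be a smooth family of diffeomorphisms with $\varphi_s(z)=z+sv(z)+O(s^2)$. Then
\[
\frac d{ds}\Big|_{s=0}\log\int_{\varphi_s(D)^n}|\Delta|^\beta\prod_ie^{V(z_i)}d^2z_i=\Re\mathcal L_v[\Theta].
\]
In particular, $\Re\mathcal L_v[\Theta]=0$ if $v$ is tangent to $\eta$.
\end{prop}

\begin{proof}
After the substitution $z_i\mapsto\varphi_s(z_i)$, the derivative is the real part of
\begin{equation}\label{A}
\E_V\Big[2\sum_i\partial v(z_i)+b\sum_{i\ne j}\frac{v(z_i)-v(z_j)}{z_i-z_j}+2\sum_iv(z_i)\partial V(z_i)\Big].
\end{equation}
Let $\mathcal L_v$ act in the variable $z$. It annihilates holomorphic functions, and $v(x)=\mathcal L_v[\kk_z(x)]$ by the Cauchy--Pompeiu formula. It follows that
\begin{gather*}
\partial v(x)=-\mathcal L_v[\partial_z\kk_z(x)],\qquad
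\frac{v(x)-v(y)}{x-y}=\mathcal L_v[\kk_z(x)\kk_z(y)],\\
v(x)\partial V(x)=\mathcal L_v[\kk_z(x)\partial V(z)].
\end{gather*}
With $m_0=\int\kk_z\rho$, the expectation \eqref{A} is thus $\mathcal L_v$ applied to
\[
-2\partial m_0+bm_0^2+b\iint\kk_z\kk_zh+2m_0\,\partial V.
\]
Since $2=Q+b$, this differs from $\Theta$ by a holomorphic function.
\end{proof}

\subsection{Estimates inside the domain}

Inserting \eqref{split} into \eqref{Theta} gives $\Sigma=\Sigma_1+2\Sigma_2+\Sigma_3+\Sigma_4$ in $D$, where
\begin{align*}
\Sigma_1&=\Cov(X(u_z),X(u_z)),&\Sigma_2&=\Cov\Big(\sum_i\kappa_z(z_i),X(u_z)\Big),\\
\Sigma_3&=\iint\kappa_z(x)\kappa_z(y)h(x,y),&\Sigma_4&=\pv\int\kappa_z(x)^2\rho(x).
\end{align*}
For harmonic $u$, put
\begin{equation}\label{r}
r(x;u)=\rho(x)u(x)+\int h(x,y)u(y)\,d^2y.
\end{equation}
Then $\Cov(\sum_i\phi(z_i),X(u))=\int\phi\,r(\cdot\,;u)$, and $|r(x;u)|\le2\rho(x)\sup_D|u|$ by \eqref{sumrule}.

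Let $D^\delta=\{x\in D:d(x)\ge\delta\}$. By \eqref{kappa} and Lemma~\ref{lem:density}, for $z\in K$ and small $\delta$,
\[
\int_{D^\delta}|\kappa_z|\rho\le C\log\frac1\delta,\qquad
\sup_{D\smallsetminus D^\delta}|\kappa_z|\le C\delta,\qquad
\int_{D\smallsetminus D^\delta}|\kappa_z|^2\rho\le C\delta .
\]
Combining these with \eqref{var} and \eqref{sumrule}, we get, uniformly in $n$,
\begin{align}
\Sigma_2(z)&=\int_{D^\delta}\kappa_z(x)\,r(x;u_z)\,d^2x+O\Big(\sqrt{\delta\Var X(u_z)}\Big),\label{S2}\\
\Sigma_3(z)&=\iint_{D^\delta\times D^\delta}\kappa_z(x)\kappa_z(y)h(x,y)+O\Big(\delta\log\frac1\delta\Big).\label{S3}
\end{align}
In \eqref{S3}, the region where both variables are outside $D^\delta$ is handled by $2|\kappa_z(x)\kappa_z(y)|\le|\kappa_z(x)|^2+|\kappa_z(y)|^2$. Finally, if $\psi$ is a test function supported in $K$, then
\begin{equation}\label{S4}
\int\psi\,\Sigma_4=\int_D\tilde\psi\,\rho,\qquad
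\tilde\psi(x)=\pv\int\psi(z)\kappa_z(x)^2d^2z,\qquad|\tilde\psi|\le C\|\psi\|_{C^1}\,d^2 .
\end{equation}

\begin{lemma}\label{lem:interior}
If $n\ge n_0$, $\|V\|_R\le\varepsilon n$ and $\psi$ is supported in $K$, then
\[
\Big|\int\psi\,\Theta\Big|\le C\|\psi\|_{C^1}\Big(1+\sup_{z\in K}\Var X(u_z)\Big)\le Cn\|\psi\|_{C^1}.
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:mean} for the terms of $\Theta$ that contain $m$, and \eqref{S2}--\eqref{S4} with a fixed $\delta$ for $\Sigma$. The second inequality follows from \eqref{var}.
\end{proof}

\subsection{The loop equation on the boundary}

Fix $R>1$ and numbers $\max(r_0,1/R)<y_0<x_0<y_1<1$. Let $n\ge n_0$ and $\|V\|_R\le\varepsilon n$, and write $\mu_j=\E_V\xi_j$. By \eqref{faber}, for $1<|\omega|<R$,
\[
M(\omega):=\omega g'(\omega)\,m(g(\omega))=n+\mu(\omega)+p(\omega),
\]
where
\[
\mu(\omega)=\sum_{j\ge1}\mu_j\omega^{-j},\qquad p(\omega)=\frac1b\,\omega\,\partial_\omega(V\circ g)=\sum_{j\in\mathbb Z}p_j\omega^j.
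\]
Here $|p_j|\le C\|V\|_R\,y_0^{|j|}$. Also put $\gamma=\omega g''/g'=\sum_{j\ge1}\gamma_j\omega^{-j}$, so that $|\gamma_j|\le Cy_0^j$. The chain rule gives
\begin{equation}\label{ext}
\omega^2g'^2\,\Theta\circ g=bM^2-Q\omega M'+Q(1+\gamma)M+b\,\omega^2g'^2\,\Sigma\circ g=:\sum_{j\in\mathbb Z}\theta_j\omega^j .
\end{equation}

Let $\chi$ be a smooth function of $|\omega|$ that equals one near $\{|\omega|\ge1\}$ and vanishes near $\{|\omega|\le y_1\}$. For $j\in\mathbb Z$, define $v_j(g(\omega))=\chi(\omega)g'(\omega)\omega^{j+1}$, extended by zero to the rest of $D$. For every $\alpha\in\C$ the field $\alpha v_j-\bar\alpha v_{-j}$ is tangent to $\eta$. So Proposition~\ref{prop:var} gives $\mathcal L_{v_j}[\Theta]=\overline{\mathcal L_{v_{-j}}[\Theta]}$. The contour integral in $\mathcal L_{v_j}[\Theta]$ is $\theta_{-j}$. Hence, for $j\ge1$,
\begin{equation}\label{loop}
(2bn+Qj)\mu_j+2bn\,(p_{-j}-\bar p_j)+Qn\gamma_j+b\sum_{i=1}^{j-1}\mu_i\mu_{j-i}=\mathcal E_j .
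\end{equation}
The remainder $\mathcal E_j$ is made of the following three parts.
\begin{enumerate}
\item The integrals of $\Theta$ against $\dbar v_{\pm j}$. Since $\|\dbar v_{\pm j}\|_{C^1}\le Cy_1^{-j}$, Lemma~\ref{lem:interior} bounds them by $Cy_1^{-j}(1+\sup_K\Var X(u_z))$.
\item The coefficient of $\omega^{-j}$ in the last term of \eqref{ext}. That term contains only negative powers of $\omega$. By Cauchy's estimate, the coefficient is at most $Cy_1^{-j}\sup_{|\omega|=1/y_1}\Var X(\kk_{g(\omega)})$.
\item The coefficients of $\omega^{\pm j}$ in $\big(2bp+Q(1+\gamma)\big)\mu+bp^2-Q\omega p'+Q(1+\gamma)p$.
\end{enumerate}
Put $A_J=\sum_{j\le J}x_0^j|\mu_j|$. Since $x_0^{|i-j|}\le x_0^{j}x_0^{-|i|}$ and $y_0<x_0$, the third part contributes at most
\[
C(1+\|V\|_R)A_\infty+C(1+\|V\|_R)^2
\]
to $\sum_jx_0^j|\mathcal E_j|$. Trivially $A_\infty\le Cn$, and the variances in the first two parts are at most $Cn$ by \eqref{var}. Thus
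\begin{equation}\label{crude}
\sum_{j\ge1}x_0^j|\mathcal E_j|\le Cn(1+\|V\|_R).
\end{equation}

\begin{prop}\label{prop:subgauss}
For each $R>1$, after decreasing $\varepsilon$ and increasing $n_0$, the following holds for $n\ge n_0$. If $\|V\|_R\le\varepsilon n$, then
\begin{equation}\label{meanbound}
\sum_{j\ge1}x_0^j|\E_V\xi_j|\le C(1+\|V\|_R).
\end{equation}
For all $V$,
\begin{equation}\label{subgauss}
\log\E\,e^{X(V)}\le C(1+\|V\|_R^2).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{loop} and \eqref{crude}, $A_J\le A_{J-1}^2/(2n)+B$, where $B=C(1+\|V\|_R)$. We may assume that $B\le n/2$. Then induction on $J$ gives $A_J\le2B$, which is \eqref{meanbound}. For $\|V\|_R\le\varepsilon n$, \eqref{subgauss} follows from \eqref{meanbound}, the inequality $1/R<x_0$, and
\begin{equation}\label{integrate}
\log\E\,e^{X(V)}=\int_0^1\E_{sV}X(V)\,ds .
\end{equation}
For larger $V$, use $|X(V)|\le Cn\|V\|_R\le C\|V\|_R^2/\varepsilon$.
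\end{proof}

Suppose now that $\|V\|_R$ stays bounded. By \eqref{meanbound}, \eqref{subgauss} and the inequalities of Jensen and Cauchy--Schwarz,
\begin{equation}\label{varbound}
\E_V|X(u)|^2\le C\|u\|_{R'}^2\qquad\text{for every }R'>1,
\end{equation}
where $C$ depends on $R'$ and on the bound for $V$.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Fix $V$. By \eqref{varbound} and \eqref{meanbound}, all three parts of $\mathcal E_j$ are bounded in $n$. Dividing \eqref{loop} by $2bn$ gives
\begin{equation}\label{limitmean}
\lim_{n\to\infty}\E_V\xi_j=\bar p_j-p_{-j}-\frac Q{2b}\gamma_j .
\end{equation}
For a real analytic function $\phi$ on $\eta$, let $\hat\phi_j$ be the Fourier coefficients of $\phi\circ g$ on $\T$. Since $\partial_\theta(V\circ g)=ib(p-\bar p)$ on $\T$, the right side of \eqref{limitmean} equals $(j/b)\hat\phi_{-j}$, where
\[
\phi=V+Q\log|g'\circ g^{-1}| .
\]
Let $\sigma_\phi=-\Delta\phi^e/(2\pi\beta)$, with $\Delta$ the Laplacian. This is a signed measure on $\eta$ of total mass zero, and
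\begin{equation}\label{potential}
U^{\sigma_\phi}=\frac{\phi^e-\phi^e(\infty)}{\beta}\quad\text{on }\C .
\end{equation}
Expanding \eqref{potential} at infinity by \eqref{faber} shows that $\int\Phi_j\,d\sigma_\phi=(j/b)\hat\phi_{-j}$. Using \eqref{meanbound} to pass to the limit in the Faber series of $u$, we get
\[
\lim_{n\to\infty}\E_VX(u)=\int u\,d\sigma_\phi=\frac1{2\beta}\Dir(u,\phi).
\]
The theorem now follows from \eqref{integrate} and bounded convergence.
\end{proof}

Convergence of Laplace transforms implies convergence of moments. So, for the gas \eqref{density} and real harmonic $u,u'$,
\begin{equation}\label{limitcov}
\lim_{n\to\infty}\Cov(X(u),X(u'))=\int u\,d\sigma_{u'} .
\end{equation}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:bulk}}\label{sec:proofs}

\subsection{Outline of the proof}

By Proposition~\ref{prop:var}, it is enough to find the limit of $\Theta$ inside $D$ when $V=0$. We first show that conditioning on particles in the bulk does not change the limiting law of the $\xi_j$. A conformal map close to the identity changes the gas by a harmonic potential and by a small quadratic form in the $\xi_j$. Neither affects the bulk, so the bulk limit is conformally invariant. Rotational symmetry around each point then makes $\Sigma_3$ and $\Sigma_4$ vanish in the limit, while $\Sigma_2\to0$ by the first step. The remaining terms of $\Theta$ are multiples of $SF$.

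\subsection{Conformal invariance of the bulk}

\begin{lemma}\label{lem:palm}
Fix distinct $x_1,\dots,x_k\in D$.
\begin{enumerate}
\item[(a)] The finite-dimensional laws of $(\xi_j)_{j\ge1}$ converge to the same limit under $\E^x$ and under $\E$.
\item[(b)] For each $R'>1$ there is $c>0$, independent of $x$, such that $\exp\big(c(\sum_jR'^{-j}|\xi_j|)^2\big)$ has bounded expectation as $n\to\infty$, under both $\E^x$ and $\E$.
\item[(c)] For $V=0$, $y\in D$ and $u$ harmonic near $\overline D$, we have $r(y;u)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{palm}, for real harmonic $u$,
\begin{equation}\label{ratio}
\frac{\E^xe^{X(u)}}{\E\,e^{X(u)}}=\frac{\rho_k^{n,u}(x)}{\rho_k^n(x)} .
\end{equation}
For fixed $u$ this tends to $1$ by Lemma~\ref{lem:sandwich}. With Theorem~\ref{thm:clt}, this proves (a). It also shows that $\E^xX(u)-\E X(u)\to0$, which proves (c), because $r(y;u)=\rho(y)(\E^yX(u)-\E X(u))$.

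By \eqref{negcor}, Lemma~\ref{lem:density} and the inequality $\rho_k^n\ge\rho_k^k$, the ratio \eqref{ratio} is at most a constant $C_x$ independent of $u$ and $n$. So \eqref{subgauss} holds under $\E^x$ with an extra additive constant. Take $1<R<R'$, and apply it to real multiples of $\Re\Phi_j$ and $\Im\Phi_j$. We get $\E^x\exp(cR^{-2j}|\xi_j|^2)\le C_x'$, with $c$ independent of $x$, $j$ and $n$. The same holds under $\E$. Now (b) follows from Jensen's inequality with weights proportional to $(R/R')^j$.
\end{proof}

\begin{prop}\label{prop:step}
Fix $D'=D_{t_0}$ and a neighborhood $U$ of $\overline{D'}$. There is $\delta>0$ with the following property. Suppose that $|t-t_0|<\delta$, that $f$ is holomorphic with $|f(z)-z|<\delta$ on $U$, and that $f$ maps $D'$ conformally onto $D=D_t$. Then
\[
\rho_k^D(f(x_1),\dots,f(x_k))\prod_{i=1}^k|f'(x_i)|^2=\rho_k^{D'}(x_1,\dots,x_k).
\]
\end{prop}

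\begin{proof}
Let $\Phi_j$, $\xi_j$, $\E$ and $\E^x$ refer to $D'$. For some $R'>1$ that depends only on $U$ and $D'$,
\[
\log\frac{f(z)-f(z')}{z-z'}=\sum_{j,l\ge0}L_{jl}\Phi_j(z)\Phi_l(z'),\qquad L_{jl}=L_{lj},\qquad|L_{jl}|\le C\delta R'^{-j-l}.
\]
Define a harmonic function $V_n$ near $\overline D$ by
\[
V_n\circ f=-\beta n\Re\sum_{l\ge1}L_{0l}\Phi_l-Q\log|f'| .
\]
For a fixed $R>1$ close enough to $1$, and small $\delta$, the norm of $V_n$ relative to $D$ satisfies $\|V_n\|_R\le C\delta n\le\varepsilon n$. By Lemma~\ref{lem:sandwich}, the correlation functions of the gas in $D$ with potential $V_n$ converge to $\rho_k^D$.

Pull this gas back to $D'$ by $f$. Its density becomes proportional to
\[
|\Delta|^\beta\exp\Big(b\sum_{i,i'}\log\Big|\frac{f(z_i)-f(z_{i'})}{z_i-z_{i'}}\Big|+\sum_i\big(Q\log|f'(z_i)|+V_n(f(z_i))\big)\Big),
\]
where a diagonal term of the double sum means $\log|f'(z_i)|$. By the choice of $V_n$, this is a constant times $|\Delta|^\beta e^Y$, with
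\[
Y=b\Re\sum_{j,l\ge1}L_{jl}\xi_j\xi_l,\qquad|Y|\le C\delta\Big(\sum_jR'^{-j}|\xi_j|\Big)^2 .
\]
By \eqref{palm}, at distinct points the pulled back correlation functions equal $\rho_k^n(x)\,\E^x[e^Y]/\E[e^Y]$.

For small $\delta$, Lemma~\ref{lem:palm}(b) shows that $e^Y$ is uniformly integrable under both laws. Applied with a smaller radius, it also shows that the tails of the series for $Y$ are small in probability, uniformly in $n$. By Lemma~\ref{lem:palm}(a), $\E^x[e^Y]$ and $\E[e^Y]$ therefore have the same positive limit. This proves the identity at distinct points. At other points both sides vanish.
\end{proof}

Apply the proposition with $t=t_0=0$ to the automorphisms of $\D$ that are close to the identity. They generate all automorphisms, so $\rho_k^{\D}$ is M\"obius invariant. Next apply it to the composition of the Riemann map of $D_{t_0}$ with the inverse Riemann map of $D_t$, which is allowed by Section~\ref{sec:interp}. It shows that the set of $t$ for which \eqref{covariance} holds is open and closed in $[0,1]$. This proves \eqref{covariance}. In particular, $\rho_1^D=a\lambda^2$ for a constant $a>0$.

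\subsection{The limit of $\Theta$}

In the rest of the paper $V=0$. Put $h^D=\rho_2^D-\rho_1^D\otimes\rho_1^D$. By Fatou's lemma, $\int|h^D(x,y)|\,d^2y\le\rho_1^D(x)$.

Fix $z\in D$ and choose $F$ with $F(z)=0$. Then \eqref{kappa} reads $\kappa_z(x)=-F'(z)(1-|F(x)|^2)/F(x)$. The automorphism of $D$ that multiplies $F$ by $e^{i\theta}$ multiplies $\kappa_z$ by $e^{-i\theta}$. By \eqref{covariance}, it preserves the measures with densities $\rho_1^D$, $h^D$ and $h^D(z,\cdot)$. Hence
\begin{equation}\label{symmetry}
\int h^D(z,x)\kappa_z(x)\,d^2x=0,\qquad\iint\kappa_z\kappa_zh^D=0,\qquad\pv\int\kappa_z^2\rho_1^D=0.
\end{equation}
In the last integral we may excise $\{|F(x)|<\epsilon|F'(z)|\}$ instead of $B(z,\epsilon)$, since these sets differ by an area $O(\epsilon^3)$.

\begin{lemma}\label{lem:limitmean}
As $n\to\infty$, $m\to(Q/b)\,\partial\log\lambda$ locally uniformly in $D$.
\end{lemma}

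\begin{proof}
By \eqref{split} and \eqref{r},
\[
\int h(z,x)\kk_z(x)\,d^2x=\int h(z,x)\kappa_z(x)\,d^2x+r(z;u_z)-\rho(z)u_z(z).
\]
In the first term on the right, the part outside $D^\delta$ is $O(\delta)$ by \eqref{sumrule}. On $D^\delta$ we can use dominated convergence. So this term tends to zero by \eqref{symmetry}. The second term tends to zero by Lemma~\ref{lem:palm}(c).

By \eqref{bbgky} and \eqref{lambda}, $m-b^{-1}\partial\log\rho$ therefore converges to $-\partial\log\lambda$, pointwise and locally boundedly. In the same sense, $\log\rho\to\log a+2\log\lambda$. Hence $m\to(2/b-1)\,\partial\log\lambda$ in distributions. The convergence is locally uniform by Lemma~\ref{lem:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Only the value of $a$ remains to be found. Since $\dbar m=\pi\rho$, Lemma~\ref{lem:limitmean} and \eqref{lambda} give $\pi a=Q/b=(4-\beta)/\beta$.
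\end{proof}

\begin{prop}\label{prop:stress}
As $n\to\infty$, $\Theta\to\dfrac{c(\beta)}6\,SF$ in the sense of distributions in $D$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:limitmean} and \eqref{lambda},
\[
bm^2-Q\,\partial m\to\frac{Q^2}b\big((\partial\log\lambda)^2-\partial^2\log\lambda\big)=-\frac{Q^2}{2b}\,SF .
\]
The functions $\Sigma_1,\Sigma_2,\Sigma_3$ are bounded on $K$, by \eqref{varbound}, \eqref{S2} and \eqref{S3}. So for these it is enough to find pointwise limits.

Let $n\to\infty$ and then $\delta\to0$ in \eqref{S2} and \eqref{S3}. By dominated convergence, Lemma~\ref{lem:palm}(c) and \eqref{symmetry}, we get $\Sigma_2\to0$ and $\Sigma_3\to0$. By \eqref{S4} and Lemma~\ref{lem:density}, $\Sigma_4$ converges in distributions to $\pv\int\kappa_z^2\rho_1^D$, which is zero.

It remains to treat $\Sigma_1$. On $\eta$ we have $\ell_z(x)=\log|z-x|$, and $\ell_z^e(\infty)=\int\log|z-x|\,d\nu_e(x)=0$ because the capacity is one. So \eqref{potential} gives
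\[
\int\ell_z\,d\sigma_{\ell_{z'}}=-U^{\sigma_{\ell_{z'}}}(z)=-\frac1\beta\,\ell_{z'}(z),\qquad z,z'\in D.
\]
The limit in \eqref{limitcov} is bilinear, and $u_z=2\partial_z\ell_z$. Hence
\[
\lim_{n\to\infty}\Cov(X(u_z),X(u_{z'}))=-\frac4\beta\,\partial_z\partial_{z'}\ell_{z'}(z)
=\frac1b\,\partial_z\partial_{z'}\log\frac{F(z)-F(z')}{z-z'} .
\]
At $z'=z$ this equals $SF(z)/(6b)$. Adding up, $\Theta\to\big(\frac16-\frac{Q^2}{2b}\big)SF=\frac{c(\beta)}6SF$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\chi$ be the cutoff of Section~\ref{sec:var}, transported to the $z$-plane by $g_t$ and extended by zero inside $D_t$. The maps
\[
\varphi_s(z)=z+\chi(z)\big(g_{t+s}\circ g_t^{-1}(z)-z\big)
\]
take $D_t$ onto $D_{t+s}$ for small $s$. Their velocity at $s=0$ is $v_t=\chi\,(\partial_tg_t)\circ g_t^{-1}$.

Outside $D_t$, both $v_t$ and $\Theta$ are holomorphic, with $v_t=O(z^{-1})$ and $\Theta=O(z^{-2})$ at infinity. So the contour integral in $\mathcal L_{v_t}[\Theta]$ vanishes, and Proposition~\ref{prop:var} gives
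\[
\frac d{dt}\log Z_n^\beta(D_t)=-\frac1\pi\Re\int_{D_t}\dbar v_t\;\Theta\,d^2z .
\]
By Lemma~\ref{lem:interior} and \eqref{varbound}, the right side is bounded uniformly in $t\in[0,1]$ and $n\ge n_0$. Let $F_t$ be a Riemann map of $D_t$. Proposition~\ref{prop:stress} and bounded convergence yield
\[
\lim_{n\to\infty}\log\frac{Z_n^\beta(D_1)}{Z_n^\beta(\D)}=c(\beta)\,\Lambda,\qquad
\Lambda=-\frac1{6\pi}\int_0^1\Re\int_{D_t}\dbar v_t\;SF_t\,d^2z\,dt .
\]
The number $\Lambda$ does not depend on $\beta$, and our argument includes $\beta=2$. In that case \cite[Theorem 1.2]{JV} states that the limit is $-I^L(\eta)/12$ for every domain of capacity one bounded by a Weil--Petersson curve, and in particular by an analytic curve. Since $c(2)=-2$, we conclude that $\Lambda=I^L(\eta)/24$. As $\bar Z_n^\beta$ and $I^L$ are invariant under affine maps, this proves \eqref{main}. \qed

\end{document}
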